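\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ub}{\overline{u}}
\newcommand{\zb}{\overline{z}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\err}{\mathfrak{r}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\step}[1]{\medskip\noindent\underline{\textbf{#1}}\medskip}

\title[Backward uniqueness for isentropic Euler]{Backward uniqueness for large bounded entropy solutions of the isentropic Euler equations}
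\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-dimensional isentropic Euler equations with a strictly convex pressure law. We prove that a bounded, vacuum-free entropy solution which agrees with a Lipschitz solution at some time agrees with it at all earlier times. The entropy solution is not assumed to be small or to have bounded variation. This is the time reversal of the weak-strong uniqueness theorem of Dafermos and DiPerna, and it solves the initial data identification problem for the states of Lipschitz flows. We deduce it from a unique continuation theorem across spacelike curves. As consequences, a nonconstant flow never becomes constant, and at every positive time the velocity decreases across every jump. The proof combines a superlinear estimate for the energy of waves that are about to disappear with a one-sided De Giorgi estimate for the Riemann invariants.
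\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the isentropic Euler equations for a density $\rho$ and a momentum $m$ on the line,
\begin{equation}\label{eqn:Euler}
\begin{cases}
\rho_t+m_x=0\\
m_t+\left(\frac{m^2}{\rho}+p(\rho)\right)_x=0 .
\end{cases}
\end{equation}
The pressure is smooth, with $p'>0$ and $p''>0$ on $(0,\infty)$. This covers $p=\rho^\gamma$ for every $\gamma>1$. We write $u=(\rho,m)$ for the state, $f(u)$ for the flux, $v=m/\rho$ for the velocity and $a=\sqrt{p'(\rho)}$ for the sound speed. The characteristic speeds are $\lambda_1=v-a$ and $\lambda_2=v+a$.

\begin{definition}[Entropy Solution]\label{defn:entropy}
A weak solution $u$ of \eqref{eqn:Euler} on an open set is an entropy solution if it takes values in a compact convex set $K\subset\{\rho>0\}$ and
\[
\eta(u)_t+q(u)_x\le0
\]
for every $C^2$ entropy pair $(\eta,q)$, defined near $K$, with $\eta$ convex on $K$.
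\end{definition}

The set $K$ may be arbitrarily large, and enlarging it preserves the definition. The class contains the vanishing viscosity limits whose approximations stay in $K$. It also contains all vacuum-free $BV$ solutions with Lax shocks, once $K$ is taken to contain the relevant arcs of the shock curves (see \cite[Chapter 8]{dafermos_book}). Here and below, vacuum-free means that $\rho$ has a positive lower bound. An entropy solution on $(0,T)\times\R$ is weakly continuous in time up to $t=0$ and $t=T$, and $u(t)$ always denotes this representative.

\medskip

Dafermos \cite{dafermos} and DiPerna \cite{diperna79} proved that an entropy solution which agrees with a Lipschitz solution at one time agrees with it at all \emph{later} times. Their argument gives nothing at earlier times, because the entropy dissipation then has the wrong sign. It leaves open whether a flow can contain shocks, erase all of them, and arrive exactly at a smooth state.

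This is the uniqueness part of the problem of \emph{initial data identification}, or inverse design, which asks for all data that evolve into a given profile. For a scalar law with uniformly convex flux the problem was studied by Gosse and Zuazua \cite{gosse_zuazua} and solved by Colombo and Perrollaz \cite{colombo_perrollaz}. In particular, an attainable profile has a single preimage exactly when it is continuous. These results rest on the Lax--Hopf formula. Liard and Zuazua \cite{liard_zuazua} gave a proof for the Burgers equation by generalized characteristics, with the stated aim of reaching systems. The published extensions that we know treat discontinuous scalar fluxes \cite{ancona_talamini}, triangular systems \cite{ADGR} and chromatography \cite{CDDP}, all of which have an underlying scalar structure. In a related direction, Bressan and Coclite \cite{bressan_coclite} showed that for certain $2\times2$ systems some small $BV$ data cannot be steered to a constant state from the boundary.

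Gas dynamics differs from the scalar case in an essential way: a shock of one family emits waves of the other family, and these can cancel a shock completely. One must exclude a cascade in which the two families annihilate each other. For large $L^\infty$ solutions this has to be done without a bound on the number of waves and without a well-posedness theory.

\subsection{Backward Uniqueness}

Our first result excludes every such cascade.

\begin{theorem}\label{thm:backward}
Let $u$ be an entropy solution of \eqref{eqn:Euler} on $(0,T)\times\R$, and let $\ub$ be a bounded, vacuum-free Lipschitz solution on $[0,T]\times\R$. Suppose $u(T)=\ub(T)$ on an interval $(x_1,x_2)$, where $-\infty\le x_1<x_2\le\infty$. Then
\[
u=\ub\quad\text{almost everywhere in}\quad\{(t,x): 0<t<T,\ h_1(t)<x<h_2(t)\},
\]
where $h_i$ is the $i$-characteristic of $\ub$ through $(T,x_i)$, and $h_i=x_i$ if $x_i$ is infinite. In particular, if $u(T)=\ub(T)$ on $\R$, then $u=\ub$ and $u(0)=\ub(0)$.
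\end{theorem}

The region is the full backward domain of determinacy of the interval. A vacuum-free Lipschitz profile always has a backward Lipschitz solution for a short time. The theorem therefore says that an entropy solution can reach such a profile only along that solution, for as long as the latter exists. It also gives a form of backward stability.

\begin{corollary}\label{cor:stability}
An entropy solution on $(0,T)\times\R$ which is constant at time $T$ is constant. More generally, let $\ub$ be as in Theorem \ref{thm:backward} and let $u_n$ be entropy solutions with a common set $K$. If $u_n(T)\to\ub(T)$ in the sense of distributions, then $u_n\to\ub$ in $L^1_{loc}((0,T)\times\R)$.
\end{corollary}

\begin{remark}
Some regularity of the final profile is necessary. Both Riemann invariants decrease from left to right across a weak shock. Hence the profile consisting of one weak shock is reached both by the traveling shock and by two centered compression waves which focus at time $T$.
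\end{remark}

\begin{remark}
We do not treat solutions with vacuum, solutions known to satisfy only the inequalities for weak entropies, or final profiles that are merely continuous. We also make no claim about times before the backward Lipschitz solution breaks down.
\end{remark}

\subsection{Unique Continuation}

Theorem \ref{thm:backward} follows from a local statement of Holmgren type. We call a function $\Phi$ \emph{spacelike at $P$} for $\ub$ if it is differentiable at $P$ and
\[
\Phi_t+\lambda_i(\ub)\Phi_x>0\quad\text{at }P,\qquad i=1,2.
\]
Then $\{\Phi>\Phi(P)\}$ is the future side of the level set through $P$.

\begin{theorem}\label{thm:UC}
Let $u$ be an entropy solution and $\ub$ a vacuum-free Lipschitz solution of \eqref{eqn:Euler} near a point $P$. Let $\Phi$ be spacelike at $P$ for $\ub$. If $u=\ub$ on $\{\Phi>\Phi(P)\}$ near $P$, then $u=\ub$ in a neighborhood of $P$.
\end{theorem}

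The condition on $\Phi$ involves only $\ub$. The unknown solution may contain much faster waves.

\subsection{Jumps at Positive Times}

Strong traces for $L^\infty$ solutions were established by Vasseur \cite{vasseur} for scalar laws, by Golding \cite{golding} for \eqref{eqn:Euler} with $\gamma=3$, and by Talamini \cite{talamini26} for genuinely nonlinear $2\times2$ systems; see also \cite{AMT,talamini25}. They identify the jump at almost every point of a curve, but they do not see individual interaction points. Our last result holds at every point where the profile has one-sided limits.

\begin{theorem}\label{thm:jump}
Let $u$ be an entropy solution of \eqref{eqn:Euler} on $(0,T)\times\R$. Suppose $u(T)$ has essential left and right limits $u_L\neq u_R$ at a point. Then
\begin{equation}\label{eqn:jump}
v_L-v_R\ \ge\ \max\left\{a_L\frac{\rho_R-\rho_L}{\rho_R},\ a_R\frac{\rho_L-\rho_R}{\rho_L}\right\},
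\end{equation}
and in particular $v_R<v_L$.
\end{theorem}

Thus the Riemann problem $(u_L,u_R)$ always produces a shock and never a vacuum. This rules out one route to the formation of vacuum at positive times, a question going back to Liu and Smoller \cite{liu_smoller}. It says nothing about densities that tend to zero gradually.

\subsection{Proof Overview}

In Section \ref{sec:prelim}, we collect the entropies we need and the two results that we quote, DiPerna's compactness theorem and Talamini's trace theorem.

In Section \ref{sec:onesided}, we show that a Riemann invariant which exceeds a constant by little in $L^1$ exceeds it by little in $L^\infty$. Golding \cite{golding} proved this one-sided estimate for $\gamma=3$, by adapting the De Giorgi argument of Silvestre \cite{silvestre}. We replace the averaging lemma used there by an interaction estimate, which works for every pressure law considered here.

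In Section \ref{sec:small}, we prove unique continuation under a smallness assumption on the energy:

\begin{proposition}\label{prop:small}
For each $\kappa>0$ there are $\eps_0,r_0\in(0,1)$, depending only on $p$, $K$ and $\kappa$, with the following property. Let $u$ be an entropy solution and $\ub$ a Lipschitz solution in $B_1$, both with values in $K$. Let $\varphi$ be a linear function with $|\nabla\varphi|=1$ and $\varphi_t+\lambda_i(\ub)\varphi_x\ge\kappa$ in $B_1$ for $i=1,2$. If
\[
u=\ub\ \text{ in }B_1\cap\{\varphi>0\},\qquad \|\nabla\ub\|_{L^\infty}\le\eps_0,\qquad \iint_{B_1}|u-\ub|^2\le\eps_0,
\]
then $u=\ub$ in $B_{r_0}$.
\end{proposition}

The idea is as follows. A wave of amplitude $\delta$ fills a strip of width about $\delta$, so it has mass $\delta^2$ and energy $\delta^3$. Its own nonlinearity cannot remove it in finite time. To erase it, the flow must dissipate energy of order $\delta^2$ inside the strip, much more than the wave contains. So the energy that disappears is superlinear in the energy that was available, and a De Giorgi iteration shows that there was none. To make this precise, we test an entropy inequality with a function of the primitive of another entropy. This device is related to the passage from entropy solutions to viscosity solutions in \cite{DOW,lamy_otto}.

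In Section \ref{sec:liouville}, we remove the smallness when $\ub$ is constant. The trace theorem forces the boundary of the undisturbed region to be characteristic almost everywhere. The one-sided estimate then produces a peak of this boundary at which the energy is small, contradicting Proposition \ref{prop:small}.

In Section \ref{sec:proofs}, we obtain the main results by blow-up.

\section{Preliminaries}\label{sec:prelim}

\subsection{Entropies}

Set $\psi(\rho)=\int_1^\rho a(s)\,ds/s$. The Riemann invariants are $w=v-\psi$ and $z=v+\psi$, and
\[
\partial_w\lambda_1=\partial_z\lambda_2=\tfrac12\left(1+\rho a'/a\right)>0 .
\]
We may change $p$ away from the densities in $K$, keeping $p',p''>0$, so that $p'(0^+)>0$. Then $(w,z)$ maps $\{\rho>0\}$ diffeomorphically onto $\R^2$. The reflection $(x,m)\mapsto(-x,-m)$ exchanges $z$ and $-w$, so statements about $z$ have counterparts for $w$.

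We regard an entropy pair $F=(F_0,F_1)=(\eta,q)$ as a vector field in the $(t,x)$-plane, and we write $F\wedge F'=F_0F_1'-F_0'F_1$. Let $F_*$ be the mechanical energy and its flux. The energy is uniformly convex on $K$, and $\mu:=-\dv F_*(u)$ is a nonnegative measure. For every $C^2$ pair, $C\eta_*\pm\eta$ is convex on $K$ if $C\gtrsim\|\eta\|_{C^2}$. Hence
\begin{equation}\label{eqn:production}
|\dv F(u)|\lesssim\|\eta\|_{C^2(K)}\,\mu .
\end{equation}

Entropy pairs are the solutions of $q_w=\lambda_1\eta_w$, $q_z=\lambda_2\eta_z$. Equivalently, $\eta$ solves
\[
(\lambda_2-\lambda_1)\eta_{wz}=(\partial_z\lambda_1)\eta_w-(\partial_w\lambda_2)\eta_z .
\]
Following Perthame and Tzavaras \cite{perthame_tzavaras} (see also \cite{AMT}), let $\Theta^\xi$ be the solution of this equation with the Goursat data
\[
\Theta^\xi(0,z)=1,\qquad \Theta^\xi(w,\xi)=\exp\left(-\int_0^w\frac{\partial_w\lambda_2}{\lambda_2-\lambda_1}(w',\xi)\,dw'\right).
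\]
Its flux $\Xi^\xi$ can be normalized so that $\Xi^\xi=\lambda_2\Theta^\xi$ on $\{z=\xi\}$. The pair $X^\xi=(\Theta^\xi,\Xi^\xi)$ is smooth in $(\xi,w,z)$. By the normalization, $\int_k^zg(\xi)X^\xi(u)\,d\xi$ is an entropy pair for every smooth $g$. We will use in particular
\[
G_n^{k,+}=\one_{z>k}\int_k^z|\xi-k|^nX^\xi\,d\xi,\qquad G_n^{k,-}=\one_{z<k}\int_z^k|\xi-k|^nX^\xi\,d\xi .
\]
For large $n$ these play the role of Lax's exponential entropies \cite{lax}. For $n\ge2$ they are $C^2$ pairs, and
\[
|G_n^{k,\pm}|\lesssim(z-k)_\pm^{n+1},\qquad|\partial_kG_n^{k,\pm}|\lesssim(z-k)_\pm^n .
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:entropies}
The following hold uniformly for states in $K$ and levels $\xi\le\xi'$ and $k$ within distance $1$ of $z(K)$.
\begin{enumerate}
\item[(i)] We have $\Theta^\xi\ge c-C|z-\xi|$, $\ \Xi^\xi=\lambda_2(w,\xi)\Theta^\xi+O(|z-\xi|^2)$, and
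\[
X^\xi\wedge X^{\xi'}\ge(\xi'-\xi)\left(c-C|z-\xi|-C|z-\xi'|\right).
\]
\item[(ii)] Let $g\ge0$ be smooth, and let $F$ be $\one_{z>k}\int_k^zgX^\xi d\xi$ or $\one_{z<k}\int_z^kgX^\xi d\xi$. Then $\dv F(u)\le C\|g\|_{C^1}\,\mu$ for every entropy solution.
\item[(iii)] There is an even integer $N\ge2$ with the following properties. For $n\in\{N,2N\}$ and any interval $J$ between $k$ and $z$ with $z$ as an endpoint,
\[
\int_J|\xi-k|^n\Theta^\xi\,d\xi\ge c\int_J|\xi-k|^n\,d\xi .
\]
The entropies of $G_N^{k,+}$ and $G_{2N}^{k,+}$ are convex on $K$. Finally,
\[
\pm\,G_N^{k,\pm}\wedge G_{2N}^{k,\pm}\ge c\,(z-k)_\pm^{3N+3}.
\]
\end{enumerate}
\end{lemma}

\subsection{Compactness and Traces}

The first result is DiPerna's theorem for genuinely nonlinear $2\times2$ systems. Its hypothesis on the entropy productions follows from \eqref{eqn:production} and Murat's lemma.

\begin{lemma}[\cite{diperna83}; \protect{\cite[Chapter 17]{dafermos_book}}]\label{lem:compact}
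A sequence of entropy solutions with a common set $K$ has a subsequence which converges in $L^1_{loc}$ to an entropy solution.
\end{lemma}

The second result is the following theorem of Talamini \cite[Theorem 1.8]{talamini26}. Consider a strictly hyperbolic, genuinely nonlinear $2\times2$ system on a rectangle in Riemann coordinates, and a weak solution for which every $C^2$ entropy has a Radon measure as its production. Then, at almost every point of any Lipschitz curve $x=h(t)$, the solution has an approximate limit from each side. We use it in this form:

\begin{lemma}\label{lem:trace}
Let $u$ be an entropy solution on $\R^2$ and let $\tau:\R\to\R$ be Lipschitz. For almost every $x$, the blow-ups of $u$ at $(\tau(x),x)$ converge in $L^1_{loc}$ to a function which is constant on each side of the tangent line.
\end{lemma}

\begin{proof}
Talamini's theorem applies by \eqref{eqn:production}. Up to a null set, the part of the graph where $\tau'\ne0$ is covered by countably many $C^1$ curves $x=h(t)$ tangent to it. For the part where $\tau'=0$, replace $t$ by $t+\eps x$ with $\eps$ small. The new system has conserved variable $u+\eps f(u)$, the same Riemann invariants, speeds $\lambda_i/(1+\eps\lambda_i)$ and entropy pairs $(\eta+\eps q,q)$. It satisfies the same hypotheses, and the tangents are no longer horizontal.
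\end{proof}

\subsection{Notation}

\begin{itemize}
\item Constants $c,C>0$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $p$ and $K$. In Section \ref{sec:small} they may also depend on $\kappa$.
\item $B_r(P)$ is a ball in the $(t,x)$-plane, $B_r=B_r(0)$, and $\nabla=(\partial_t,\partial_x)$. The total variation of a measure is $\|\cdot\|$.
\item Bars denote quantities evaluated at $\ub$, and $d=u-\ub$. Note that $|d|\simeq|w-\overline w|+|z-\zb|$.
\item On a convex domain, $V$ denotes a Lipschitz potential of $d$:
\begin{equation}\label{eqn:V}
V_x=d,\qquad V_t=-\left(f(u)-f(\ub)\right).
\end{equation}
\end{itemize}

\section{A One-Sided Estimate}\label{sec:onesided}

We start with a version of the interaction estimate of Bony and Varadhan; see \cite{bony,golse_perthame} and, for $2\times2$ systems, \cite{talamini25}.

\begin{lemma}\label{lem:interaction}
Let $F,F'$ be bounded, compactly supported vector fields on $\R^2$ whose divergences are measures. If $F_0,F_0'\ge0$, then
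\[
\left|\iint F\wedge F'\right|\le2\,\|\dv F\|\,\|\dv F'\| .
\]
\end{lemma}

\begin{proof}
By mollification we may assume the fields are smooth. Then $\int F_0\,dx\le\|\dv F\|$ at every time, and likewise for $F'$. Put $M=\int_{-\infty}^xF_0$ and $b=\int_{-\infty}^x\dv F$, so that $M_t=b-F_1$. Integrating by parts,
\[
\iint F\wedge F'=-\iint M\dv F'-\iint bF_0' .
\]
We conclude using $|M|\le\|\dv F\|$ and $\int\sup_x|b|\,dt\le\|\dv F\|$.
\end{proof}

\begin{lemma}\label{lem:onesided}
For each $\eps\in(0,1)$ there is $\eps'>0$ such that, for every entropy solution in $B_1$ and every $k\in z(K)$,
\[
\iint_{B_1}(z-k)_+\le\eps'\qquad\text{implies}\qquad z\le k+\eps\ \text{ almost everywhere in }B_{1/2}.
\]
\end{lemma}

\begin{proof}
Let $k_j=k+\eps(1-2^{-j})$, $r_j=(1+2^{-j})/2$ and $U_j=\iint_{B_{r_j}}(z-k_j)_+^{N+1}$. Take a cutoff $\zeta\ge0$ supported in $B_{r_j}$, equal to $1$ on $B_{r_{j+1}}$, with $|\nabla\zeta|\lesssim2^j$. For $n\in\{N,2N\}$, convexity gives
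\[
\dv\left(\zeta G_n^{k_j,+}(u)\right)\le|\nabla\zeta|\,|G_n^{k_j,+}(u)| .
\]
The left side has total integral zero, so its total variation is at most $C2^jU_j$. By Lemmas \ref{lem:interaction} and \ref{lem:entropies}(iii),
\[
U_{j+1}\le\left(\frac{2^{j+1}}{\eps}\right)^{2N+2}\iint_{B_{r_{j+1}}}(z-k_j)_+^{3N+3}\le C^{j+1}\eps^{-2N-2}\,U_j^2 .
\]
Hence $U_j\to0$ if $U_0\lesssim\eps'$ is small enough.
\end{proof}

\section{Unique Continuation for Small Energy}\label{sec:small}

In this section, we prove Proposition \ref{prop:small}. We normalize $V$ to vanish on $B_1\cap\{\varphi\ge0\}$.

\step{Step 1: Waves in a thin tube}

The following lemma is the main estimate of the paper. Let $h$ be a $2$-characteristic of $\ub$. For $0<\delta\le1$ and $0<t_1-t_0\le1$, consider a closed tube
\[
\mathcal T=\{(t,x):t_0\le t\le t_1,\ |x-h(t)|\le5\delta\}\subset B_1 .
\]

\begin{lemma}\label{lem:tube}
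There is $\eps_1>0$, depending only on $p$ and $K$, with the following property. Suppose that $d$ and $V$ vanish near the top $\mathcal T\cap\{t=t_1\}$, that $t_0$ is a Lebesgue point of $t\mapsto u(t)\in L^1_{loc}$, and that
\begin{equation}\label{eqn:tubehyp}
\|\nabla\ub\|_{L^\infty}\le\eps_1,\qquad\sup_{\mathcal T}|V|\le\eps_1\delta,\qquad\mu(\mathcal T)\le\eps_1\delta^2,\qquad\iint_{\mathcal T}|d|^3\le\eps_1\delta^3 .
\end{equation}
Then
\begin{equation}\label{eqn:tube}
\int_{t_0}^{t_1}\int_{|x-h(t)|\le\delta}(z-\zb)^2\,dx\,dt\lesssim\delta^3+\delta^{3/2}\left(\int_{|x-h(t_0)|\le5\delta}|d(t_0,x)|^2\,dx\right)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu>0$ be a small constant to be fixed below, and set
\[
\eps_1=\nu^2,\qquad\alpha=\nu\delta,\qquad H=\nu^{3/2}\delta^2 .
\]
The implicit constants in this proof do not depend on $\nu$. The invariant $\zb$ has a constant value $k$ along $h$. Put
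\[
\omega=z(u)-k,\qquad\lambda=\lambda_2(w(u),k),\qquad\err=|d|^3+\eps_1^2\delta^2 .
\]
On $\mathcal T$ we have $\omega=z-\zb+O(\eps_1\delta)$, so $|\omega|^3\lesssim\err$. Also $\iint_{\mathcal T}\err\lesssim\eps_1\delta^3$.

\medskip
\noindent\emph{A transversal coordinate.} Define
\[
Y=x-h(t)+\gamma(t)\cdot V,\qquad\gamma(t)=-\frac{\partial_w\lambda_2}{\lambda_2-\lambda_1}\,D_uw\quad\text{evaluated at }\ub(t,h(t)).
\]
By \eqref{eqn:V},
\[
Y_t+\lambda Y_x=\lambda-\dot h+\gamma\cdot\left(\lambda d-f(u)+f(\ub)\right)+\dot\gamma\cdot V .
\]
Since $D_uw$ is a left eigenvector for $\lambda_1$, the terms linear in $d$ cancel. Thus
\begin{equation}\label{eqn:Y}
|Y_t+\lambda Y_x|\lesssim|d|^2+\eps_1\delta,\qquad|Y_x-1|\lesssim|d|,\qquad|Y-(x-h)|\le\delta/2 .
\end{equation}
We will not need $Y$ to be monotone in $x$.

\medskip
\noindent\emph{Two entropies.} With $g(\xi)=1+M(\xi-k)^N$, let
\[
A=\int_k^zgX^\xi\,d\xi,\qquad B=\one_{\omega>\alpha}\int_{k+\alpha}^zgX^\xi\,d\xi+\one_{\omega<-\alpha}\int_z^{k-\alpha}gX^\xi\,d\xi .
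\]
For $|\omega|$ below a fixed threshold, $B_0\ge0$ by Lemma \ref{lem:entropies}(i). Above the threshold, $B_0\ge0$ by Lemma \ref{lem:entropies}(iii), once the constant $M$ is large and $\nu$ is small. Evaluating at $u$ and using \eqref{eqn:production} and Lemma \ref{lem:entropies}(ii), we have
\begin{equation}\label{eqn:divAB}
|\dv A|\lesssim\mu,\qquad\dv B\le C\mu,\qquad B_0\ge0 .
\end{equation}
Next, $|A_0|+|B_0|\lesssim|\omega|$, and Lemma \ref{lem:entropies}(i) gives
\[
A_1-\lambda A_0=\tfrac12\Theta^z\,\partial_z\lambda_2\,\omega^2+O(|\omega|^3),\qquad|B_1-\lambda B_0|\lesssim\omega^2 .
\]
Write $F\cdot\nabla Y=F_0(Y_t+\lambda Y_x)+(F_1-\lambda F_0)Y_x$. By \eqref{eqn:Y} and Young's inequality,
\begin{equation}\label{eqn:AY}
A\cdot\nabla Y\ge c\,\omega^2-C\err,\qquad|A\cdot\nabla Y|+|B\cdot\nabla Y|\lesssim\omega^2+\err .
\end{equation}
If $\omega>\alpha$, then $A=B+\int_k^{k+\alpha}gX^\xi d\xi$, so that
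\[
A\wedge B=\int_k^{k+\alpha}\!\!\int_{k+\alpha}^zg(\xi)g(\xi')\,X^\xi\wedge X^{\xi'}\,d\xi'\,d\xi\ge(c-C|\omega|)\,\alpha|\omega|(|\omega|-\alpha).
\]
The same bound holds if $\omega<-\alpha$, and $B=0$ otherwise. Hence
\begin{equation}\label{eqn:AB}
A\wedge B\ge\alpha\left(c\,\omega^2-C\alpha^2-C\err\right).
\end{equation}

From now on $A$, $B$ and $\mu$ denote mollifications at a small scale, while $\omega$ and $Y$ are unchanged. Then \eqref{eqn:divAB} still holds. So do \eqref{eqn:AY} and \eqref{eqn:AB}, after adding to $\err$ a term which tends to zero in $L^1(\mathcal T)$. As $\mathcal T$ is closed, for all small scales we still have $\iint_{\mathcal T}\mu\lesssim\eps_1\delta^2$ and $\iint_{\mathcal T}\err\lesssim\eps_1\delta^3$.

\medskip
\noindent\emph{The primitive of $A$.} Let $b(t)=\int_{|x-h(t)|\le5\delta}|\dv A|\,dx$, and define on $\mathcal T$
\[
W(t,x)=\int_{h(t)}^xA_0(t,x')\,dx'+\int_t^{t_1}\left[(A_1-\dot hA_0)(s,h(s))-b(s)\right]ds .
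\]
Then $W_x=A_0$ and $W_t=-A_1+\beta$, where $\beta=b+\int_{h(t)}^x\dv A$ lies in $[0,2b]$. Therefore
\begin{equation}\label{eqn:W}
B\cdot\nabla W=A\wedge B+\beta B_0\ge A\wedge B,\qquad\iint_{\mathcal T}\beta\lesssim\eps_1\delta^3,\qquad|W(t_1,\cdot)|\lesssim\eps_1\delta^2 .
\end{equation}
The last bound holds because $|\omega|\lesssim\eps_1\delta$ near the top. In particular $|W(t_1,\cdot)|\le H/4$ for $\nu$ small.

The field $(Y_x,-Y_t)$ is divergence free and orthogonal to $\nabla Y$. Test it with $\Psi(Y,W)$, where $\Psi$ vanishes for $|Y|\ge4\delta$ and $|\Psi_W|\le1$. Since $Y_xW_t-Y_tW_x=-A\cdot\nabla Y+\beta Y_x$, we get
\begin{equation}\label{eqn:identity}
\left[\int\Psi(Y,W)\,Y_x\,dx\right]_{t=t_0}^{t=t_1}=-\iint_{\mathcal T}\Psi_W\,A\cdot\nabla Y+O(\eps_1\delta^3).
\end{equation}
The functions $\Psi$ used below are built from Lipschitz functions of one variable, so the chain rule applies. Fix cutoffs $\chi,\chi_1$ with values in $[0,1]$ and derivatives $O(1/\delta)$, such that
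\[
\one_{[-2\delta,2\delta]}\le\chi_1\le\one_{[-3\delta,3\delta]}\le\chi\le\one_{[-4\delta,4\delta]} .
\]

\medskip
\noindent\emph{Low values of $W$ persist backward.} We claim that
\begin{equation}\label{eqn:claim}
\min_xW(t_0,x)\le H .
\end{equation}
Suppose not. The function $\Psi=\chi(Y)(-H-W)_+$ then vanishes at both $t_0$ and $t_1$. By \eqref{eqn:identity} and \eqref{eqn:AY},
\begin{equation}\label{eqn:low}
\iint\chi(Y)\,\one_{W<-H}\,\omega^2\lesssim\eps_1\delta^3 .
\end{equation}
Now introduce the barrier $L(y)=H(1-|y|/\delta)$ and set
\[
\Gamma=\min\{(L(Y)-W)_+,H\},\qquad\Psi=\chi_1(Y)\,\Gamma,\qquad\Sigma=\{0<L(Y)-W<H\}.
\]
Then $0\le\Psi\le H$, and $\Psi=0$ at $t_0$. Testing the inequality for $B$ in \eqref{eqn:divAB} with $\Psi$, and dropping the nonnegative term at $t_1$, gives
\[
\iint\chi_1\one_\Sigma\left(B\cdot\nabla W-L'(Y)\,B\cdot\nabla Y\right)\le C\eps_1H\delta^2+\iint\chi_1'\,\Gamma\,B\cdot\nabla Y .
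\]
Where $\chi_1'\Gamma\ne0$ we have $\chi(Y)=1$ and $W<L(Y)\le-H$. By \eqref{eqn:AY} and \eqref{eqn:low}, the right side is therefore $O(\eps_1H\delta^2)$. On the left we use \eqref{eqn:W}, \eqref{eqn:AB} and \eqref{eqn:AY}. Since $|L'|=\nu^{1/2}\alpha$, the term $L'\,B\cdot\nabla Y$ is absorbed for $\nu$ small. Dividing by $\alpha$, we obtain
\begin{equation}\label{eqn:Sigma}
\iint\chi_1\one_\Sigma\,\omega^2\lesssim\alpha^2\delta+\eps_1\delta^3\lesssim\nu^2\delta^3 .
\end{equation}
Finally, insert the same $\Psi$ in \eqref{eqn:identity}. At time $t_1$ we have $Y=x-h$, and $\Psi\ge H/4$ for $|Y|\le\delta/2$. Hence, by \eqref{eqn:AY} and \eqref{eqn:Sigma},
\[
\tfrac14\nu^{3/2}\delta^3=\tfrac14H\delta\le\iint\chi_1\one_\Sigma\,A\cdot\nabla Y+C\eps_1\delta^3\lesssim\nu^2\delta^3 .
\]
This is false for $\nu$ small. We fix such a $\nu$, and \eqref{eqn:claim} is proved.

\medskip
\noindent\emph{Conclusion.} Let $\Lambda=\int_{|x-h(t_0)|\le5\delta}|A_0(t_0,x)|\,dx$. It bounds the oscillation of $W(t_0,\cdot)$. Since $\int\chi(Y)Y_x\,dx=\int\chi(y)\,dy\in[0,8\delta]$ and $Y_x$ is bounded, \eqref{eqn:claim} yields
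\[
\int\chi(Y)\,W\,Y_x\,dx\,\Big|_{t=t_0}\le8\delta H+C\delta\Lambda .
\]
Using $\Psi=\chi(Y)W$ in \eqref{eqn:identity}, together with \eqref{eqn:AY} and \eqref{eqn:W}, we find $\iint\chi(Y)\,\omega^2\lesssim\delta^3+\delta\Lambda$. Now remove the mollification. As $t_0$ is a Lebesgue point, $\Lambda$ converges to a limit bounded by $C\int|\omega(t_0,x)|\,dx$. Since $\chi(Y)=1$ for $|x-h|\le\delta$, the Cauchy--Schwarz inequality gives \eqref{eqn:tube}.
\end{proof}

\step{Step 2: Estimates in a lens}

Let $\varphi^\perp$ be a linear function with unit gradient orthogonal to $\nabla\varphi$. Put $\vartheta=\varphi-\kappa_1|\varphi^\perp|$, with $\kappa_1>0$ so small that
\[
\vartheta_t+\lambda_i(\ub)\vartheta_x\ge\kappa/2,\qquad|\nabla\vartheta|\le2 .
\]
Define
\[
D_s=B_1\cap\{\vartheta>-s\},\qquad e(s)=\iint_{D_s}|d|^2 .
\]
The set $D_s\cap\{\varphi\le0\}$ is a triangle of diameter $O(s)$. Any characteristic of $\ub$ through it passes from $\{\vartheta\le-s\}$ to $\{\varphi\ge s\}$ in time $O(s)$. We fix $s_0\in(0,1)$ so small that, for $s\le s_0$, all the triangles and tubes below lie in $B_{1/2}$ and the tubes have duration at most $1$. We also take $\eps_0\le\eps_1$.

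Fix $s,\sigma>0$ with $s+5\sigma\le s_0$. Set $E=e(s+5\sigma)$ and $\theta=1/(3N+1)$.

\begin{lemma}\label{lem:lens}
If $0<E\le(\sigma/2)^3$, then
\begin{gather}
\mu(D_{s+4\sigma})+\esssup_t\int_{\{x:(t,x)\in D_{s+4\sigma}\}}|d|^2\,dx\lesssim E/\sigma,\label{eqn:cacc}\\
\iint_{D_{s+3\sigma}}|d|^3\lesssim\sigma^{-2\theta}E^{1+\theta},\label{eqn:cubic}\\
\sup_{D_{s+3\sigma}}|V|\lesssim\sigma^{-1/2}E^{2/3}.\label{eqn:supV}
\end{gather}
\end{lemma}

\begin{proof}
Let $\zeta_j$ be a nondecreasing function of $\vartheta$, equal to $1$ on $D_{s+j\sigma}$ and to $0$ outside $D_{s+(j+1)\sigma}$, with $|\nabla\zeta_j|\lesssim1/\sigma$. Its product with any quantity that vanishes on $\{\varphi>0\}$ has compact support.

The relative energy pair $F_*(u|\ub)$ has size $O(|d|^2)$, density comparable to $|d|^2$, and divergence $-\mu+O(|\nabla\ub|\,|d|^2)$; see \cite[Chapter 5]{dafermos_book}. Multiplying by $\zeta_4$ and integrating gives \eqref{eqn:cacc}.

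Next, let $n\in\{N,2N\}$ and consider $G_n^{k,\pm}(u)$ with the variable level $k=\zb(t,x)$. This field is the limit of $\int j_\eps(k-\zb)\,G_n^{k,\pm}(u)\,dk$, where $j_\eps$ is a mollifier. Differentiating under the integral and using \eqref{eqn:production}, we find
\[
|\dv G_n^{\zb,\pm}(u)|\lesssim\mu+|\nabla\zb|\,|z-\zb|^n .
\]
So $\|\dv(\zeta_3G_n^{\zb,\pm}(u))\|\lesssim E/\sigma$ by \eqref{eqn:cacc}. Lemmas \ref{lem:interaction} and \ref{lem:entropies}(iii), and their counterparts for $w$, give
\[
\iint_{D_{s+3\sigma}}|d|^{3N+3}\lesssim(E/\sigma)^2 .
\]
Interpolation with the $L^2$ bound yields \eqref{eqn:cubic}.

Finally, $V_t+Df(\ub)V_x=O(|d|^2)$. Let $V_1,V_2$ be the components of $V$ in a smooth basis of eigenvectors of $Df(\ub)$. Then
\[
\partial_t|V_i|+\partial_x\left(\lambda_i(\ub)|V_i|\right)\ge-C\left(|V|+|d|^2\right).
\]
The weight $\zeta_4$ is nondecreasing along both families of characteristics. Gr\"onwall's inequality, run backward in time, gives $\sup_t\int\zeta_4|V|\,dx\lesssim E$. Consider a point of $D_{s+3\sigma}$ with $\varphi\le0$. The horizontal interval of radius $r=E^{1/3}$ about it lies in $D_{s+4\sigma}$. By \eqref{eqn:cacc}, at this point $|V|\lesssim E/r+(rE/\sigma)^{1/2}$, which is \eqref{eqn:supV}.
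\end{proof}

\step{Step 3: Covering by tubes}

\begin{lemma}\label{lem:superlinear}
We have $e(s)\lesssim\sigma^{-1}E^{1+\theta/4}$.
\end{lemma}

\begin{proof}
Let $c_0$ be a small constant. If $E>c_0\sigma^8$ or $E=0$, the claim follows from $e(s)\le E$. So assume $0<E\le c_0\sigma^8$.

Let $h_y$ be the $2$-characteristic of $\ub$ with $h_y(0)=y$. For $\eps_0$ small, the maps $y\mapsto h_y(t)$ distort distances by a factor of at most $2$. We consider only dyadic intervals $I$ of length $\delta_I\le2E^{1/3}$ such that $h_y$ meets $D_s\cap\{\varphi\le0\}$ for some $y\in I$. Let $h$ be the characteristic from the center of $I$. Let $\mathcal T_I$ be the tube about $h$ with $\delta=\delta_I$, from the time when $\vartheta=-s-2\sigma$ on $h$ to the time when $\varphi=\sigma$ on $h$. For $c_0$ small we have $10\delta_I<\sigma$. Hence $\mathcal T_I\subset D_{s+3\sigma}$, and its top lies in $\{\varphi>0\}$. Tubes from intervals of equal length have bounded overlap.

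Call $I$ \emph{good} if
\[
\mu(\mathcal T_I)\le\eps_1\delta_I^2\qquad\text{and}\qquad\iint_{\mathcal T_I}|d|^3\le\eps_1\delta_I^3 .
\]
By \eqref{eqn:cacc} and \eqref{eqn:cubic}, all intervals with $\delta_I\ge E^{1/3}$ are good if $c_0$ is small. Start from the dyadic length in $[E^{1/3},2E^{1/3})$. Bisect an interval whenever its length exceeds $E^{3/5}$ and it has no bad child. This produces a family $\mathcal I$ of disjoint good intervals, belonging to $n\lesssim\log(1/E)$ generations.

Each $I\in\mathcal I$ either has $\delta_I\le E^{3/5}$ or has a bad child $I'$. In the second case
\[
\delta_I^3\lesssim\delta_I\,\mu(\mathcal T_{I'})+\iint_{\mathcal T_{I'}}|d|^3 .
\]
Summing one generation at a time and using Lemma \ref{lem:lens},
\begin{equation}\label{eqn:sum}
\sum_{I\in\mathcal I}\delta_I^3\lesssim E^{6/5}+n\left(\sigma^{-1}E^{4/3}+\sigma^{-2\theta}E^{1+\theta}\right)\lesssim n\,\sigma^{-1}E^{1+\theta}.
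\end{equation}

Fix $I\in\mathcal I$. Since $\delta_I\ge E^{3/5}/2$, estimate \eqref{eqn:supV} gives $|V|\le\eps_1\delta_I$ on $\mathcal T_I$ for $c_0$ small. The curve $h$ spends a time at least $c\sigma$ in $\{-s-2\sigma<\vartheta<-s-\sigma\}$. So we may choose a Lebesgue time $t_0$ in this window with
\[
\int_{|x-h(t_0)|\le5\delta_I}|d(t_0,x)|^2\,dx\lesssim\sigma^{-1}\iint_{\mathcal T_I}|d|^2 .
\]
Apply Lemma \ref{lem:tube} to the part of $\mathcal T_I$ after $t_0$. The domain of integration on the left of \eqref{eqn:tube} contains every point of $D_s\cap\{\varphi\le0\}$ lying on some $h_y$ with $y\in I$. Summing over $\mathcal I$, the Cauchy--Schwarz inequality and \eqref{eqn:sum} give
\[
\iint_{D_s}(z-\zb)^2\lesssim\sum\delta_I^3+\left(\sum\delta_I^3\right)^{1/2}\left(\frac{nE}{\sigma}\right)^{1/2}\lesssim n\,\sigma^{-1}E^{1+\theta/2}.
\]
The same bound holds for $w-\overline w$, and $nE^{\theta/4}\lesssim1$.
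\end{proof}

\step{Step 4: Proof of Proposition \ref{prop:small}}

Let $e_j=e\left(s_0(1+2^{-j})/2\right)$. Lemma \ref{lem:superlinear} gives $e_{j+1}\le C2^je_j^{1+\theta/4}$, and $e_0\le\eps_0$. Thus $e_j\to0$ if $\eps_0$ is small. So $d=0$ in $D_{s_0/2}$, which contains $B_{r_0}$ for $r_0=s_0/4$. \qed

\begin{remark}
This proof uses only strict hyperbolicity, genuine nonlinearity, a uniformly convex entropy, and Riemann coordinates on a rectangle containing $K$. It does not use the convexity statement in Lemma \ref{lem:entropies}(iii). So Proposition \ref{prop:small} holds for every smooth $2\times2$ system with these properties.
\end{remark}

We record the version for curved boundaries.

\begin{lemma}\label{lem:curved}
The conclusion of Theorem \ref{thm:UC} holds if, in addition, $\liminf_{r\to0}r^{-2}\iint_{B_r(P)}|d|^2=0$.
\end{lemma}

\begin{proof}
Take $P=0$ and let $\varphi$ be the normalized differential of $\Phi$ at $P$. Near $P$ it satisfies the hypothesis of Proposition \ref{prop:small} for some $\kappa>0$. For all small $r$, we have $d=0$ on $B_r\cap\{\varphi>r_0r/4\}$. Apply the rescaled proposition in the ball of radius $r/2$ centered at $(r_0r/4)\nabla\varphi$. Its smallness conditions hold for a suitable small $r$, and the ball in its conclusion contains $P$.
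\end{proof}

\section{A Liouville Theorem}\label{sec:liouville}

In this section, $\ub\in K$ is a constant state. We prove:

\begin{proposition}\label{prop:liouville}
Let $u$ be an entropy solution on $\R^2$ and let $\varphi$ be a linear function which is spacelike for $\ub$. If $u=\ub$ on $\{\varphi>0\}$, then $u\equiv\ub$.
\end{proposition}

The convexity of the pressure enters through one component of the potential.

\begin{lemma}\label{lem:Z}
On a convex domain, let $Z=(-\lambda_1(\ub),1)\cdot V$. Then
\begin{gather}
Z_t+\lambda_2(\ub)Z_x=-R,\qquad\text{where }R\simeq|d|^2,\label{eqn:ZR}\\
Z_x=\rho(v-\overline v)+\overline a(\rho-\rb)\le C(z-\zb)_+-c|d|^2,\label{eqn:Zx}
\end{gather}
and for any two points with $t>t'$,
\begin{equation}\label{eqn:hopf}
Z(t,x)\le Z(t',x')+C\,\frac{|x-x'-\lambda_2(\ub)(t-t')|^2}{t-t'} .
\end{equation}
\end{lemma}

\begin{proof}
The vector $(-\lambda_1,1)$ is a left eigenvector for $\lambda_2$. This gives \eqref{eqn:ZR} with
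\[
R=\rho(v-\overline v)^2+p(\rho)-p(\rb)-p'(\rb)(\rho-\rb).
\]
The function $\rho\mapsto\rho(\psi(\rho)-\psi(\rb))$ is uniformly convex on $K$ and has derivative $\overline a$ at $\rb$. Hence $Z_x\le\rho(z-\zb)-c(\rho-\rb)^2$. Since $|d|^2\lesssim(\rho-\rb)^2+|z-\zb|$, this gives \eqref{eqn:Zx}.

Finally, $Z_t+\lambda_2(\ub)Z_x\le-cZ_x^2$, and by Jensen's inequality this persists under mollification. Along a segment with speed $\lambda_2(\ub)+y$, the mollified function has time derivative at most $yZ_x-cZ_x^2\le y^2/(4c)$. Integrating gives \eqref{eqn:hopf}.
\end{proof}

We now prove Proposition \ref{prop:liouville}. After a Galilean transformation and a change of units, $\overline v=0$ and $\lambda_2(\ub)=-\lambda_1(\ub)=1$. The half-plane is then $\{t>sx\}$ with $|s|<1$. Let $S$ be the essential support of $d$, and suppose for contradiction that $S\neq\emptyset$. Define
\[
\tau(x)=\sup\{t-|x-y|:(t,y)\in S\}.
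\]
Because $S\subset\{t\le sx\}$, the supremum is attained and $\tau(x)\le sx$. The function $\tau$ is $1$-Lipschitz, and $d=0$ above its graph. If the supremum at $x$ is attained at some $y\ne x$, then $\tau$ increases with unit slope from $x$ toward $y$. Consequently,
\begin{equation}\label{eqn:contact}
(\tau(x),x)\in S\quad\text{if $x$ is a local maximum of $\tau$, or if }|\tau'(x)|<1 .
\end{equation}
Normalize $V$ to vanish on and above the graph. By \eqref{eqn:ZR}, $Z$ is nonincreasing in the direction $(1,1)$. Every line in this direction enters $\{t>sx\}$, so $Z\ge0$ everywhere.

\step{Step 1: The graph is characteristic almost everywhere}

Let $x$ be a point where $|\tau'(x)|<1$ and the conclusion of Lemma \ref{lem:trace} holds. The blow-up limit is an entropy solution equal to $\ub$ above the tangent line and to a constant $u^-$ below it. If the line is horizontal, the Rankine--Hugoniot condition gives $u^-=\ub$. Otherwise the line moves faster than sound relative to $\ub$, and the gas crosses it into the side where $u=\ub$. By the Lax inequalities, the flow behind an admissible shock of \eqref{eqn:Euler} is subsonic relative to the shock. So again $u^-=\ub$.

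Lemma \ref{lem:curved}, with $\Phi=t-\tau(x)$, now gives $(\tau(x),x)\notin S$. This contradicts \eqref{eqn:contact}. Hence $|\tau'|=1$ almost everywhere.

\step{Step 2: A point near which $z$ is almost below $\zb$}

Since $\tau(x)\le sx$, we cannot have $\tau'=-1$ almost everywhere. Pick $x_0$ with $\tau'(x_0)=1$, and let $x_1$ be the largest $x\ge x_0$ with $\tau(x)-\tau(x_0)=x-x_0$. It is finite because $s<1$. The left derivative of $\tau$ at $x_1$ is $1$, and every interval $(x_1,x_1+r)$ contains a point where $\tau'=-1$. Put $P_1=(\tau(x_1),x_1)$.

Fix $\eps\in(0,1/8)$. The function $Z$ vanishes at $(\tau(x_1-r),x_1-r)=P_1-(r,r)+o(r)$. By \eqref{eqn:hopf}, for $r$ small,
\[
0\le Z\lesssim\eps^2r\quad\text{on }B_{2\eps r}(P_1).
\]
Testing \eqref{eqn:ZR} with a cutoff on this ball gives
\[
(\eps r)^{-2}\iint_{B_{\eps r}(P_1)}|d|^2\lesssim\eps .
\]
Since $\eps$ is arbitrary, Lemma \ref{lem:onesided} shows that for every $\eps_2>0$,
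\begin{equation}\label{eqn:zbound}
z\le\zb+\eps_2\quad\text{in some neighborhood of }P_1 .
\end{equation}

\step{Step 3: A peak with small energy}

Take $r$ small and $x_3\in(x_1,x_1+r)$ with $\tau'(x_3)=-1$. The maximum of $\tau$ over $[x_1-r,x_3]$ is attained at neither endpoint. So $\tau$ has local maxima arbitrarily close to $x_1$. Choose one for which the corresponding point $P_2$ of the graph lies in the neighborhood from \eqref{eqn:zbound}. By \eqref{eqn:contact}, $P_2\in S$.

Translate $P_2$ to the origin. In a small ball about it, $d$ and $Z$ vanish for $t>0$, and $z\le\zb+\eps_2$. By \eqref{eqn:ZR} and \eqref{eqn:Zx}, for a large constant $M$ independent of $\eps_2$,
\[
MZ_x-Z_t=(M+1)Z_x+R\le C\eps_2-|d|^2 .
\]
For $\varrho$ small, integrate this along the segments from $(0,y)$ to $(-\varrho,y+M\varrho)$, and then over $|y|\le(M+1)\varrho$. These segments cover $B_\varrho\cap\{t<0\}$. Since $Z$ vanishes where they start and is nonnegative where they end,
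\[
\varrho^{-2}\iint_{B_\varrho}|d|^2\lesssim\eps_2 .
\]
For $\eps_2$ small, Proposition \ref{prop:small} with $\varphi=t$ and $\kappa=1$ gives $P_2\notin S$. This contradiction proves Proposition \ref{prop:liouville}. \qed

\section{Proofs of the Main Results}\label{sec:proofs}

Throughout, we enlarge $K$ so that it contains the values of $\ub$.

\begin{proof}[Proof of Theorem \ref{thm:UC}]
By Lemma \ref{lem:compact}, a sequence of blow-ups $u(P+r_n\,\cdot)$ converges in $L^1_{loc}$ to an entropy solution on $\R^2$. The limit equals $\ub(P)$ on the half-plane where the differential of $\Phi$ at $P$ is positive. By Proposition \ref{prop:liouville}, it is constant. Thus $r_n^{-2}\iint_{B_{r_n}(P)}|d|^2\to0$, and Lemma \ref{lem:curved} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:backward}]
By the classical local existence theory, $\ub$ extends as a Lipschitz solution slightly beyond $T$. Extend $u$ by $\ub$ for $t>T$ and $x_1<x<x_2$. The extension is a weak solution, because the weak traces at $T$ agree. It is an entropy solution, because convex entropies are weakly lower semicontinuous and so cannot jump upward at $t=T$. Let $S$ be the essential support of $u-\ub$. By Theorem \ref{thm:UC} with $\Phi=t$, the set $S$ does not meet $\{T\}\times(x_1,x_2)$.

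Fix $t_0\in(0,T)$, a compact interval $[x_1',x_2']\subset(x_1,x_2)$, and $\eps>0$. Choose smooth Lipschitz functions $\widetilde\lambda_i(t,x)$ with
\[
\lambda_1(\ub)-\eps<\widetilde\lambda_1<\lambda_1(\ub),\qquad\lambda_2(\ub)<\widetilde\lambda_2<\lambda_2(\ub)+\eps .
\]
Let $y_i(t,x)$ be the position at time $T$ of the integral curve of $\dot x=\widetilde\lambda_i$ through $(t,x)$. Then $\partial_xy_i>0$ and
\[
(\partial_t+\lambda_j(\ub)\partial_x)\,y_i=(\lambda_j(\ub)-\widetilde\lambda_i)\,\partial_xy_i .
\]
So $y_1$ and $-y_2$ are spacelike. Therefore
\[
\Phi=(t-t_0)(y_1-x_1')(x_2'-y_2)
\]
is spacelike in the interior of the compact set $\mathcal C=\{t_0\le t\le T,\ y_1\ge x_1',\ y_2\le x_2'\}$.

If $S$ met the interior of $\mathcal C$, then $\Phi$ would attain a positive maximum over $S\cap\mathcal C$ at some point $P$. This point is not on the top of $\mathcal C$, so it is interior. Then $u=\ub$ on $\{\Phi>\Phi(P)\}$ near $P$, and Theorem \ref{thm:UC} gives $P\notin S$, a contradiction. We conclude by letting $\eps\to0$, $t_0\to0$ and $x_i'\to x_i$.
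\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stability}]
The first claim is Theorem \ref{thm:backward} with $\ub$ constant. For the second, Lemma \ref{lem:compact} shows that every subsequence has a further subsequence converging to an entropy solution $u$. The maps $t\mapsto u_n(t)$ are uniformly Lipschitz into $W^{-1,\infty}$, so $u(T)=\ub(T)$. By Theorem \ref{thm:backward}, $u=\ub$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jump}]
Blow up at the given point. As in the preceding proof, we obtain an entropy solution on $\{t<0\}$ whose trace at $t=0$ is $u_L$ for $x<0$ and $u_R$ for $x>0$. By Theorem \ref{thm:backward}, it equals $u_L$ on $\{x<\lambda_2(u_L)t\}$.

Apply Lemma \ref{lem:Z} with $\ub=u_L$, normalizing $Z$ to vanish on this region. For $x>0$ and $t'<0$, inequality \eqref{eqn:hopf} with $x'=\lambda_2(u_L)t'$ gives
\[
x\left[\rho_R(v_R-v_L)+a_L(\rho_R-\rho_L)\right]=Z(0,x)\le Cx^2/|t'| .
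\]
Letting $t'\to-\infty$ yields the first bound in \eqref{eqn:jump}. The second follows by reflection. The maximum in \eqref{eqn:jump} is positive unless $\rho_L=\rho_R$. In that case $v_R\le v_L$, and the inequality is strict because $u_L\ne u_R$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:entropies}]
(i) The Goursat data give $\Theta^z(u)\ge c$ on $K$, and the first bound follows by smoothness. The function $\Xi^\xi-\lambda_2(w,\xi)\Theta^\xi$ vanishes on $\{z=\xi\}$, and its $z$-derivative is $(\lambda_2(w,z)-\lambda_2(w,\xi))\,\partial_z\Theta^\xi$. So it is $(z-\xi)^2$ times a smooth function. It follows that the smooth function $X^\xi\wedge X^{\xi'}/(\xi'-\xi)$ equals $(\Theta^z)^2\partial_z\lambda_2>0$ at $\xi=\xi'=z$. This gives the last bound.

(ii) Let $g$ be $C^1$ and vanish for $\xi\le k$, and let $\eta=\int_k^zg\,\Theta^\xi d\xi$. Differentiating in the conserved variables,
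\begin{equation}\label{eqn:hessian}
D^2\eta=g'(z)\,\Theta^zDz\otimes Dz+g(z)\left(\Theta^zD^2z+Dz\otimes b+b\otimes Dz\right)+\int_k^zg\,D^2\Theta^\xi\,d\xi,
\end{equation}
where $b$ is a bounded vector independent of $g$. Now let $g\ge0$ be as in the statement, and multiply it by a nondecreasing smooth approximation of $\one_{\xi>k}$. The product is bounded and its derivative is bounded below, uniformly in the approximation. So $D^2\eta\ge-C\|g\|_{C^1}$, and adding a multiple of the energy makes $\eta$ convex. This proves the bound for the approximations, and hence for the first pair. The second pair differs from the first by a smooth pair, to which \eqref{eqn:production} applies.

(iii) We treat $s=z-k>0$; the case $z<k$ is the same, with the order of the levels reversed. The mean of $z-\xi$ on $J$ for the weight $(\xi-k)^n$ is at most $s/(n+2)$. With (i), this gives the first inequality for $n$ large.

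For convexity, take $g=(\xi-k)_+^n$ in \eqref{eqn:hessian}:
\[
s^{-n}D^2\eta=\frac ns\,\Theta^zDz\otimes Dz+\Theta^zD^2z+Dz\otimes b+b\otimes Dz+O(1/n).
\]
The level curves of $z$ are $m=\rho(\mathrm{const}-\psi(\rho))$, and $(\rho\psi)''>0$. So $D^2z$ is positive on the kernel of $Dz$, and the right side is positive definite for $n$ large.

Finally, substitute $\xi=k+sy$ and $\xi'=k+sy'$. By antisymmetry and (i),
\[
G_N^{k,+}\wedge G_{2N}^{k,+}\ge s^{3N+3}\iint_{0<y<y'<1}\left(c-Cs(1-y)\right)\pi_N\,dy\,dy',
\]
where
\[
\pi_N=(yy')^N\left((y')^N-y^N\right)(y'-y)\ge0 .
\]
Restricting to $1-\frac4N<y<1-\frac3N$ and $y'>1-\frac1N$ shows that $\pi_N$ has mass at least $cN^{-3}$. Its mass on $\{y<1-\eps\}$ is at most $(1-\eps)^N$. Hence the mean of $1-y$ for the weight $\pi_N$ tends to zero as $N\to\infty$. Since $s$ is bounded, the integral is bounded below by a positive constant once $N$ is fixed large enough.
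\end{proof}

\end{document}
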